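# Exact efficiency under central differential privacy: (ε,δ)-privacy, non-quadratic losses and infinite-dimensional models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cai and Li determined the exact local minimax constant for quadratic loss in regular parametric models under zero-concentrated differential privacy (zCDP). We determine the constant under pure and approximate differential privacy, Gaussian differential privacy (GDP) and zCDP, for every power of a norm as loss, in parametric and semiparametric models. The general answer is variational, and we evaluate it in several broad cases. We also prove a private version of Pinsker's theorem for density estimation.

## 1. Previous results and what is new

Cai and Li [CL] consider $p$-dimensional models that are differentiable in quadratic mean everywhere and continuously differentiable in $L^1$. Suppose $n^2\rho_n\to\infty$ and $n\rho_n/(1+n\rho_n)\to\beta$. They prove that the local minimax risk under $\rho_n$-zCDP, for the quadratic loss with matrix $W$, is asymptotic to
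$$\Big(\frac1n+\frac1{n^2\rho_n}\Big)\inf_{\operatorname{diam}\Phi\le1}\operatorname{tr}\Big[WA_\Phi^{-1}\Big(\beta\operatorname{Cov}\Phi+\frac{1-\beta}2I\Big)A_\Phi^{-\top}\Big].\tag{1}$$
Here $A_\Phi=E[\Phi s^\top]$ and $s$ is the score. The same holds under GDP. To my knowledge this is the best general result. They leave open $(\varepsilon,\delta)$-privacy, semiparametric functionals and nonparametric estimation.

Under $(\varepsilon,\delta)$-privacy, sharp results were known for fixed queries such as counts and bounded means, and for additive noise [GRS, GV, GDGK, KSW, AR]. Nikolov and Tang [NT] showed that Gaussian noise is nearly optimal among unbiased mean estimators. For private Sobolev density estimation the rate was known [LGG], but not the constant.

The new results are these.

- **Theorem 1** gives the exact constant for all the privacy notions above, in every dimension and for all norm-power losses. It covers both the privacy-dominated and the transition regime.
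- **Theorem 2** extends (1) to semiparametric models. It assumes only $L^1$-differentiability at one point, so Fisher information may be infinite.
- **Theorem 3** gives closed forms. It shows that Gaussian noise is *not* efficient under zCDP for absolute error, and that the zCDP and GDP constants then differ.
- **Proposition 4** shows that a linear statistic plus noise, which always suffices in [CL], can be far from efficient under $(\varepsilon,\delta)$-privacy.
- **Theorem 5** gives the exact minimax constant over Sobolev classes under zCDP and GDP.

Like the local theorems of [CL], Theorems 1–3 treat the centre as known. They omit the regime $\beta=1$, where privacy is free and the classical bound applies. I do not have a closed form for every case of Theorem 1.

## 2. Results

### Privacy

Datasets are adjacent if they differ in one record. "Private" refers to one of the following three regimes. Each has a scale $r_n$ and a distribution function $F$, and we write $\xi_F\sim F$.

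| Regime | $r_n$ | $F$ |
|---|---|---|
| $\rho_n$-zCDP [BS] | $\sqrt{2\rho_n}$ | standard normal |
| $\mu_n$-GDP [DRS] | $\mu_n$ | standard normal |
| $(\varepsilon_n,\delta_n)$-DP, with $\varepsilon_n/r_n\to a\in[0,1]$ | $\varepsilon_n+\delta_n$ | $F_a$ |

The law $F_a$ has density $(1-a/2)e^{-a|z|}$ on the symmetric interval where this has mass one. The usual case $\delta_n=o(\varepsilon_n)$, including pure privacy, gives $a=1$ and the Laplace law. Except in Theorem 5, we assume
$$\sigma_n:=\frac1{nr_n}\to0,\qquad nr_n^2\to\lambda\in[0,\infty).$$
In particular $r_n\to0$.

Each regime has a distance $d$ between laws. For zCDP, with $D_\alpha$ the Rényi divergence,
$$d(Q,Q')^2=\sup_{\alpha>1}\frac2\alpha\max\{D_\alpha(Q\|Q'),D_\alpha(Q'\|Q)\}.$$
In the other regimes put $\Lambda_t(u)=F(F^{-1}(u)+t)$, extended continuously to $[0,1]$. Then $d(Q,Q')$ is the least $t\ge0$ such that $Q(A)\le\Lambda_t(Q'(A))$ and $Q'(A)\le\Lambda_t(Q(A))$ for all events $A$. We apply $d$ to random vectors through their laws.

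### Model and risk

Let $P$ be a law on a standard Borel space, and let $\mathcal T\subset L^1(P)$ be a nonzero linear space of mean-zero functions. For each $g\in\mathcal T$ there is a path of laws $P_{t,g}$. The paths and the $\mathbb R^m$-valued target $\chi$ satisfy, as $t\downarrow0$,
$$\|P_{t,g}-(1+tg)P\|_1=o(t),\qquad \chi(P_{t,g})=\chi(P)+t\dot\chi(g)+o(t),$$
with $\dot\chi$ linear. Differentiability in quadratic mean at $P$ implies the first condition.

The loss is $\ell(z)=\|z\|_*^\gamma$, for any norm $\|\cdot\|_*$ and any $\gamma>0$. We write $|\cdot|$ for the Euclidean norm. The lower local minimax constant is
$$\underline{\mathsf R}=\sup_{I\subset\mathcal T\text{ finite}}\ \liminf_n\ \inf_{T\text{ private}}\ \max_{g\in I}\ E_{P_{\sigma_n,g}^{\otimes n}}\,\ell\Big(\frac{T-\chi(P_{\sigma_n,g})}{\sigma_n}\Big).$$
Define $\overline{\mathsf R}$ in the same way with $\limsup$.

### The general constant

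Let $s=(s_1,\dots,s_p)$ be linearly independent in $\mathcal T$, and put $Bh=\dot\chi(h^\top s)$. For a finite partition $\Pi=\{C_1,\dots,C_k\}$ with $q_j=P(C_j)>0$, set
$$E_\Pi=\Big\{y\in\mathbb R^k:\sum_jy_j=0\Big\},\qquad \|y\|=\frac12\sum_j|y_j|,$$
$$(Dh)_j=\int_{C_j}h^\top s\,dP,\qquad \mathbb G\sim N\big(0,\lambda(\operatorname{diag}q-qq^\top)\big).$$
An **$L$-rule** is a Markov kernel $K$ from $E_\Pi$ to $\mathbb R^m$ such that $d(K_y,K_{y'})\le L\|y-y'\|$ and $K_{y+Dh}$ is the translate of $K_y$ by $Bh$. Its **error** is a draw $Z$ from $K_{\mathbb G}$. Define
$$\mathsf C(s)=\inf_\Pi\ \inf_{1\text{-rules}}E\ell(Z),\qquad \mathsf C=\sup_s\mathsf C(s).$$
The quantity $\mathsf C(s)$ depends only on the span of $s$ and increases with it.

**Theorem 1.** In each privacy regime, $\underline{\mathsf R}=\overline{\mathsf R}=\mathsf C$.

Suppose further that the model is parametric and continuously differentiable in $L^1$ near $\theta_0$, with linearly independent scores at $\theta_0$, and that $\chi=B\theta$. Then for every $R_n\to\infty$ with $R_n\sigma_n\to0$,
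$$\lim_n\ \inf_{T\text{ private}}\ \sup_{|\theta-\theta_0|\le R_n\sigma_n}E_\theta\,\ell\big((T-B\theta)/\sigma_n\big)=\mathsf C.$$

### Evaluating the constant

An **influence function** is a bounded $\mathbb R^m$-valued function $\psi$ with $P\psi=0$ and $P(\psi g)=\dot\chi(g)$ for all $g\in\mathcal T$. For bounded $\psi$, let $\mathcal K_\psi$ be the convex hull of the differences of points in its essential range. Following the ellipsoid functional of [NT], put
$$\Gamma(\psi)^2=\min\{\operatorname{tr}\Sigma:\ uu^\top\preceq\Sigma\ \text{ for all }u\in\mathcal K_\psi\}.$$
Call a random vector $\xi$ **admissible** for $\psi$ if $d(\xi,\xi+tu)\le|t|$ for all $u\in\mathcal K_\psi$ and $t\in\mathbb R$. Let $Z_\psi\sim N(0,P\psi\psi^\top)$ be independent of $\xi$.

**Theorem 2.** Under zCDP or GDP, with $\ell=|\cdot|^2$,
$$\mathsf C=\min\{\lambda P|\psi|^2+\Gamma(\psi)^2:\ \psi\text{ an influence function}\},$$
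where $\min\emptyset=\infty$.

With $B=W^{1/2}$ and $\lambda=2\beta/(1-\beta)$, this contains (1) for $\beta<1$. The correspondence is $\psi=BA_\Phi^{-1}(\Phi-P\Phi)$.

Let $-e_0=-1.01879\ldots$ be the largest zero of the derivative of the Airy function.

**Theorem 3.**

(a) Let $m=1$, $\lambda=0$ and $\ell=|\cdot|^\gamma$. Put $\kappa=\sup_{0\neq g\in\mathcal T}2|\dot\chi(g)|/P|g|$. Under $(\varepsilon_n,\delta_n)$-DP or GDP,
$$\mathsf C=\kappa^\gamma E|\xi_F|^\gamma.$$
Under zCDP with $\gamma=1$,
$$\mathsf C=4(e_0/3)^{3/2}\kappa\approx0.7916\,\kappa,$$
whereas the GDP value is $\sqrt{2/\pi}\,\kappa\approx0.7979\,\kappa$.

(b) Suppose $\mathcal T$ contains all bounded mean-zero functions, and $\psi$ is an influence function with nonsingular covariance. Then, for every $\lambda$,
$$\mathsf C=\inf\{E\ell(\sqrt\lambda Z_\psi+\xi):\ \xi\text{ admissible for }\psi\}.$$
If $m=1$ and $\mathcal K_\psi=[-\kappa,\kappa]$, then under $(\varepsilon_n,\delta_n)$-DP or GDP the infimum is attained at $\xi=\kappa\xi_F$. If $a=1$, $\ell=|\cdot|^2$ and $\mathcal K_\psi$ is a Euclidean ball of radius $\kappa$, then $\mathsf C=\lambda P|\psi|^2+m(m+1)\kappa^2$.

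For example, take $N(\theta,1)$ with $\lambda=0$ and $\delta_n=o(\varepsilon_n)$. Then $\kappa^2=2\pi$, and the local minimax squared error is asymptotic to $4\pi/(n\varepsilon_n)^2$.

**Proposition 4.** Consider estimating $\theta$ in $N(\theta,I_p)$, with $a=1$, $\lambda=0$ and $\ell=|\cdot|^2$. Then $\mathsf C\le8\pi p(p+1)$. In contrast, any $\xi$ admissible for any influence function satisfies $E|\xi|^2\ge c_0p^3/\log^2(p+1)$, where $c_0>0$ is absolute.

### Density estimation

On the circle $[0,1)$, let $\phi_j(x)=\sqrt2\cos2\pi jx$ and $\phi_{-j}(x)=\sqrt2\sin2\pi jx$ for $j\ge1$. Fix $\nu>1/2$ and $S>0$. Let $\mathcal F$ be the class of densities $1+\sum_{j\ne0}\theta_j\phi_j$ with $\sum|j|^{2\nu}\theta_j^2\le S$. Put
$$A_\nu=\frac{4\nu^2}{(\nu+1)(2\nu+1)},\qquad G_\nu=\sup_\mu\int_{-1}^1(1-|u|^\nu)\Big(\int(2-2\cos2\pi ut)\,\mu(dt)\Big)^{1/2}du,$$
where $\mu$ ranges over probability measures on $\mathbb R$.

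**Theorem 5.** If $n^2\rho_n\to\infty$, then under $\rho_n$-zCDP or $\sqrt{2\rho_n}$-GDP,
$$\inf_{\hat f}\sup_{f\in\mathcal F}E\|\hat f-f\|_2^2\ \sim\ \min_{N>0}\Big\{\frac S{N^{2\nu}}+\frac{A_\nu N}n+\frac{G_\nu^2N^2}{2n^2\rho_n}\Big\}.$$
Moreover $G_\nu\ge2\sqrt2\,\nu/(\nu+1)$, with equality exactly when $\nu\le1$.

Without the last term, this is the theorem of Efromovich and Pinsker [EP].

## 3. Preliminaries

**Lemma 6.**

1. $d$ is a $[0,\infty]$-valued metric with $\mathrm{TV}\le d$, and it does not increase under a Markov kernel. The relation $d\le t$ is preserved by mixtures and weak limits of pairs. Also $d(\xi_F,\xi_F+t)\le|t|$.
2. The outputs of a private mechanism on adjacent datasets are within $r_n$ in total variation. Suppose private mechanisms are run on coupled random datasets whose Hamming distances $H_n$ satisfy $r_nH_n\le t+o_P(1)$. If the two output laws converge weakly to $Q$ and $Q'$, then $d(Q,Q')\le t$.
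3. Fix $L<1$. For large $n$, every mechanism with $d\le Lr_n$ on adjacent datasets is private.
4. Let $a=1$. A kernel on a normed space satisfies $d(K_y,K_{y'})\le\|y-y'\|$ for all $y,y'$ if and only if $K_y\le e^{\|y-y'\|}K_{y'}$ for all $y,y'$.

*Proof.* For zCDP, all of part 1 except the triangle inequality consists of standard properties of Rényi divergence [vEH]. For $k>1$, Hölder's inequality gives [BS]
$$D_\alpha(Q\|Q'')\le\tfrac{k\alpha}{k\alpha-1}D_{(k\alpha-1)/(k-1)}(Q\|Q')+D_{k\alpha}(Q'\|Q'').$$
Hence $\frac2\alpha D_\alpha(Q\|Q'')\le\frac k{k-1}d(Q,Q')^2+k\,d(Q',Q'')^2$. Optimizing over $k$ gives the triangle inequality.

In the other regimes, $F$ has a symmetric log-concave density bounded by one. So $\Lambda_t$ is continuous, nondecreasing and concave, with $\Lambda_t\circ\Lambda_{t'}=\Lambda_{t+t'}$ and $\Lambda_t(u)\le u+t$. By Jensen's inequality and approximation, a bound
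$$Q(A)\le\Lambda_t(Q'(A))+\eta\tag{2}$$
for all events is equivalent to the same bound for all measurable, or all continuous, $[0,1]$-valued functions. Thus (2) is preserved by kernels, mixtures and weak limits. The last claim of part 1 is the Neyman–Pearson lemma.

For zCDP and GDP, privacy means exactly that $d\le r_n$ on adjacent datasets. Part 3 is then immediate. Part 2 follows from part 1 by conditioning on $\{r_nH_n\le t+\eta\}$.

For $(\varepsilon_n,\delta_n)$-DP, the function $t\mapsto\Lambda_t(u)$ solves $\dot u=a\min(u,1-u)+1-a$ until it reaches one. Adjacent outputs $Q,Q'$ have $\mathrm{TV}\le\varepsilon_n+\delta_n$. With $u=Q'(A)$ they also satisfy, uniformly in $u$,
$$Q(A)\le\min\{1,\ e^{\varepsilon_n}u+\delta_n,\ 1-e^{-\varepsilon_n}(1-u-\delta_n)\}=\Lambda_{r_n}(u)+o(r_n).$$
Since $\Lambda_r$ is $e^r$-Lipschitz, at most $t/r_n$ iterations give (2) with $\eta=o(1)$. Part 2 follows as before.

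Gronwall's inequality gives $\Lambda_t(u)\le e^{at}(u+(1-a)t)$. At $t=Lr_n$ this is eventually at most $e^{\varepsilon_n}u+\delta_n$, which proves part 3. It also proves "only if" in part 4. For "if", subdivide the segment from $y$ to $y'$ and iterate as above. ∎

Let $\bar{\mathbb R}^m$ be the one-point compactification of $\mathbb R^m$, with $\ell(\infty)=\infty$. Given $s$, let $s_n$ be its truncation at level $\sigma_n^{-1/2}$, recentred. Then $s_n\to s$ in $L^1(P)$. Put
$$P_{n,h}=(1+\sigma_nh^\top s_n)P.$$
Its density with respect to $P$ tends to one uniformly, for $h$ in bounded sets.

**Lemma 7.** Suppose $c=\underline{\mathsf R}<\infty$, and fix $s$. Along a subsequence there are private $U_n$ whose laws under $P_{n,h}^{\otimes n}$ converge weakly on $\bar{\mathbb R}^m$, for every $h\in\mathbb R^p$, to laws $Q_h$ with $\int\ell(z-Bh)\,Q_h(dz)\le c$.

*Proof.* Exhaust $\{h^\top s:h\in\mathbb Q^p\}$ by increasing finite sets $I_j$. Choose $n_j\uparrow\infty$ and private $T_{n_j}$ with rescaled risk at most $c+1/j$ on $I_j$. Put $U_n=(T_n-\chi(P))/\sigma_n$.

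By coupling and Lemma 6(2), replacing a sampling law $P'$ by $P''$ changes the law of $U_n$ by at most $nr_n\mathrm{TV}(P',P'')$ in total variation. So $P_{\sigma_n,h^\top s}$ may be replaced by $P_{n,h}$ at cost $o(1)$, and the resulting laws are equicontinuous in $h$. A diagonal argument gives limits $Q_h$, continuous in $h$. Lower semicontinuity gives the risk bound, first for rational $h$ and then for all $h$. ∎

## 4. Proof of Theorem 1

The lower bound combines the finite partitions of [CL] with Hunt–Stein averaging. A related reduction for linear queries appears in [BDKT].

Fix $s$, and regard partitions modulo null sets. If $\Pi'$ refines $\Pi$, summing coordinates over cells is a contraction $E_{\Pi'}\to E_\Pi$ that respects $D$ and $\mathbb G$. So rules lift to finer partitions with the same error law.

Since $P|s-E[s\mid\Pi]|$ can be made arbitrarily small, $D$ is injective for some partition $\Pi_0$. We use only refinements of $\Pi_0$. Let $A:E_\Pi\to\mathbb R^p$ be summation to $\Pi_0$ followed by a fixed left inverse. Then $AD=I$. The law of $A\mathbb G$ does not depend on $\Pi$, and $|Ay|\le a_0\|y\|$ with $a_0$ independent of $\Pi$.

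The next lemma converts a bound on truncated risk into a bound on risk.

**Lemma 8.** For each $\eta>0$ there is a random vector $Z_\eta$, with all moments finite and law independent of $\Pi$, such that the following holds. Let $b>0$ and $L\ge1$. Let $K$ be an $L$-rule, possibly with values in $\bar{\mathbb R}^m$, with error $Z$. Then there is an $\mathbb R^m$-valued $L'$-rule $K'$ with $L'<1$ whose error $Z'$ satisfies
$$E\ell(Z')\le(L+2\eta)^\gamma\Big(E\min\{\ell(Z),(3b)^\gamma\}+3^\gamma E\big[\ell(Z_\eta);\ \|Z_\eta\|_*>b\big]\Big).$$
Also $\int|z|^j\,dK'_y\le C_j(1+\|y\|)^j$ for all $j\geq1$.

*Proof.* Given $y$, draw $W\sim K_y$. Independently draw $W_0=BAy+C\xi_0$, where $\xi_0$ has independent coordinates with law $F$. For large $C$, depending only on $\eta$, $B$ and $a_0$, the kernel of $W_0$ is an $\eta$-rule. Let $Z_\eta$ be its error.

Output $W$ if $\|W-W_0\|_*\le2b$, and output $W_0$ otherwise. By Lemma 6(1), this is an $(L+\eta)$-rule $K''$. Its output is within $2b$ of $W_0$, which gives the moment bounds.

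Take $y=\mathbb G$. If $\|W_0\|_*>b$, the output has norm at most $3\|W_0\|_*$. If $\|W_0\|_*\le b$, the output has norm at most $\min(\|W\|_*,3b)$, because $W_0$ is then selected only when $\|W\|_*>b$.

Finally put $v=L+2\eta$. On input $y$, output $v$ times a draw from $K''$ at $y/v+\sqrt{1-v^{-2}}\,\mathbb G'$, where $\mathbb G'$ is an independent copy of $\mathbb G$. This is an $(L+\eta)/v$-rule, and its error is distributed as $v$ times that of $K''$. ∎

### Upper bound

Apply Lemma 8 to a nearly optimal rule, with $\eta$ small and then $b$ large. We obtain an $L$-rule $K$ with $L<1$ and with $E\ell(Z)$ arbitrarily close to $\mathsf C(s)$. By continuity in total variation and the moment bounds, $J(y)=\int\ell\,dK_y$ is continuous with polynomial growth.

Let $\hat q$ be the empirical cell frequencies and put $Y_n=(\hat q-q)/\sigma_n$. Release
$$T_n=\chi(P)+\sigma_nW,\qquad W\sim K_{Y_n}.$$
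Changing one record moves $Y_n$ by at most $r_n$, so $T_n$ is private for large $n$ by Lemma 6(3). Under $P_{\sigma_n,h^\top s}$ we have $Y_n-Dh\Rightarrow\mathbb G$, with all moments bounded. Therefore
$$E\ell(W-Bh)=EJ(Y_n-Dh)\to EJ(\mathbb G).$$
The moment bounds also make the $o(1)$ remainder in the rescaled target negligible. Every finite $I$ lies in the span of some $s$, so $\overline{\mathsf R}\le\mathsf C$.

For the parametric statement take $\theta_0=0$. Let $q(\theta)$ be the cell probabilities and put $e(\theta)=q(\theta)-q-D\theta$. Let $\vartheta$ be the local $C^1$ inverse of $\theta\mapsto A(q(\theta)-q)$. Define
$$\Xi(y)=y-e(\vartheta(\operatorname{pr}Ay)),$$
where $\operatorname{pr}$ is projection onto a small ball about zero. Since $e'(0)=0$, the ball can be chosen so that $L\cdot\operatorname{Lip}(\Xi)<1$. Moreover $\Xi$ is $C^1$ near zero, $\Xi'(0)=I$, and $\Xi(q(\theta)-q)=D\theta$ for small $\theta$.

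Now use $Y_n=\Xi(\hat q-q)/\sigma_n$. The estimator is still private. Along every sequence $\theta_n\to0$ we have $Y_n-D\theta_n/\sigma_n\Rightarrow\mathbb G$ with bounded moments. So the risk converges to $EJ(\mathbb G)$ uniformly on shrinking balls. The matching lower bound will follow from $\underline{\mathsf R}\ge\mathsf C$, because the balls eventually contain every finite set of local parameters.

### Lower bound

Assume $c=\underline{\mathsf R}<\infty$, and take $U_n$ and $Q_h$ from Lemma 7. Fix $\tau>0$ and a partition with $P|s-E[s\mid\Pi]|\le\tau$.

*Step 1: a limiting kernel.* Let $N_n(y)$ be a count vector nearest to $nq+y/r_n$. For bounded $y$, it is within $O(1)$ of this point, and $N_n(y)/n\to q$. Let $K_n(y,h)$ be the law of $U_n$ under $P_{n,h}^{\otimes n}$, conditioned on the cell counts being $N_n(y)$.

Take $(y,h)$ and $(y',h')$ in a bounded set. By applying a common random permutation, couple the two sequences of cell labels so that they differ in $\|y-y'\|/r_n+O(1)$ positions.

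Write $\bar s_{nj}=E[s_n\mid C_j]$. The density of $P_{n,h}(\cdot\mid C_j)$ with respect to $P(\cdot\mid C_j)$ is
$$1+\frac{\sigma_nh^\top(s_n-\bar s_{nj})}{1+\sigma_nh^\top\bar s_{nj}}.$$
Where the labels agree, couple the records maximally and independently. Given the labels, the number of further disagreements is a sum of independent Bernoulli variables. Its mean is at most $(\tau|h-h'|+o(1))/r_n$, and its variance is at most its mean. Since $r_n\to0$, the Hamming distance $H_n$ satisfies
$$r_nH_n\le\|y-y'\|+\tau|h-h'|+o_P(1).$$
The same bound holds in expectation, uniformly on bounded sets.

Thus $K_n$ is asymptotically equicontinuous in total variation. Along a subsequence it converges weakly, locally uniformly in $(y,h)$, to a kernel $K$. By Lemma 6(2),
$$d(K(y,h),K(y',h'))\le\|y-y'\|+\tau|h-h'|.$$
Under $P_{n,h}$ we have $(\hat q-q)/\sigma_n\Rightarrow Dh+\mathbb G$. Hence $Q_h=E\,K(Dh+\mathbb G,h)$.

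*Step 2: removing $h$.* Put $\tilde K_y=K(y,Ay)$. This kernel is $(1+a_0\tau)$-Lipschitz for $d$. Since $AD=I$,
$$\mathrm{TV}\big(Q_h,\ E\tilde K_{Dh+\mathbb G}\big)\le\tau E|A\mathbb G|\qquad\text{for every }h\in\mathbb R^p.\tag{3}$$

*Step 3: averaging.* Let $H$ be uniform on $[-R,R]^p$. Let $K^R_y$ be the law of $W-BH$, where $W\sim\tilde K_{y+DH}$. This kernel is again $(1+a_0\tau)$-Lipschitz. The total variation distance between $K^R_{y+Dh}$ and the translate of $K^R_y$ by $Bh$ is at most $\mathrm{TV}(H,H+h)$, which tends to zero as $R\to\infty$.

A subsequential weak limit is therefore a $(1+a_0\tau)$-rule with values in $\bar{\mathbb R}^m$. The function $\min(\ell,M)$ is continuous on $\bar{\mathbb R}^m$. So (3) shows that the error $Z$ of this rule satisfies
$$E\min\{\ell(Z),M\}\le c+M\tau E|A\mathbb G|\qquad\text{for all }M>0.$$

*Step 4: conclusion.* Lemma 8 now gives
$$\mathsf C(s)\le(1+a_0\tau+2\eta)^\gamma\Big(c+(3b)^\gamma\tau E|A\mathbb G|+3^\gamma E\big[\ell(Z_\eta);\|Z_\eta\|_*>b\big]\Big).$$
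Let $\tau\to0$, then $b\to\infty$, then $\eta\to0$. We obtain $\mathsf C(s)\le c$ for every $s$. ∎

### Linear estimators

Let $\psi$ be an influence function, modified on a null set to take values in its essential range. Let $\xi$ be admissible for $\psi$. For $L<1$, Lemma 6(3) shows that
$$\chi(P)+\frac1n\sum_i\psi(X_i)+\frac{\sigma_n\xi}L$$
is private for large $n$. Along every path, the sampling part of its rescaled error converges in law to $\sqrt\lambda Z_\psi$, with bounded moments. Letting $L\uparrow1$ gives
$$\mathsf C\le E\ell(\sqrt\lambda Z_\psi+\xi).\tag{4}$$

## 5. A finite-sample inequality and the proof of Theorem 2

The next lemma holds in every dimension and does not assume unbiasedness. It combines the Hájek projection with the Cauchy–Schwarz argument of [NT]. Estimate (5) is a variant of the barycentric lemma of [CL].

**Lemma 9.** For $0<\rho\le1$ there are numbers $v_\rho$, depending only on $\rho$, with $v_\rho/(2\rho)\to1$ as $\rho\to0$, such that the following holds. Let $T$ be a bounded vector-valued $\rho$-zCDP statistic of i.i.d. records. Put $\psi(x)=\sum_i(E[T\mid X_i=x]-ET)$. Then
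$$\operatorname{tr}\operatorname{Cov}T\ \ge\ \frac{E|\psi(X_1)|^2}n+\frac{\Gamma(\psi)^2}{n^2v_\rho}.$$

*Proof.* Let $q_1,q_2,q_3$ be the output densities on three datasets that agree outside one position. Put $\eta=2\sqrt\rho\log(1/\rho)$. We claim that
$$\int\frac{(q_1-q_2)^2}{q_3}\le v_\rho:=e^\eta(e^{2\rho}-1)+C\rho^2,\tag{5}$$
with $C$ absolute.

Write $l=q_1/q_2$, $w=q_2/q_3$ and $k=\rho^{-1/2}$. The integral equals $E_{q_2}[(l-1)^2w]$, and $w\le e^\eta+\rho^2w^{k+1}$. Privacy gives
$$E_{q_2}(l-1)^2\le e^{2\rho}-1,\qquad E_{q_2}l^4\le e^{12},\qquad E_{q_2}w^{2k+2}\le e^{(2k+2)(2k+3)\rho}\le e^{20}.$$
Cauchy–Schwarz proves (5).

Let $M(\mathbf x)$ and $V(\mathbf x)$ be the mean and covariance of $T$ given the dataset $\mathbf x$. Then $\operatorname{Cov}T=\operatorname{Cov}M+EV$. Orthogonal projection onto sums of functions of single records gives
$$\operatorname{tr}\operatorname{Cov}M\ge\sum_iE\big|E[T\mid X_i]-ET\big|^2\ge\frac{E|\psi(X_1)|^2}n.$$
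Let $\mathbf x^{i,x}$ be $\mathbf x$ with record $i$ replaced by $x$. For any vector $u$, Cauchy–Schwarz and (5) give
$$\big|u^\top(M(\mathbf x^{i,x})-M(\mathbf x^{i,x'}))\big|\le\big(v_\rho\,u^\top V(\mathbf x)u\big)^{1/2}.$$
Average over $\mathbf x$ and sum over $i$. This yields
$$(\psi(x)-\psi(x'))(\psi(x)-\psi(x'))^\top\preceq n^2v_\rho EV.$$
Hence $\Gamma(\psi)^2\le n^2v_\rho\operatorname{tr}EV$. ∎

*Proof of Theorem 2.* Write $\mathcal E(\psi)=\lambda P|\psi|^2+\Gamma(\psi)^2$. The upper bound is (4) with $\xi\sim N(0,\Sigma)$, where $\Sigma$ attains $\Gamma(\psi)^2$.

Since $\mu$-GDP implies $\mu^2/2$-zCDP, it suffices to prove the lower bound for zCDP. The sets $\{\psi:P\psi=0,\ \mathcal E(\psi)\le c'\}$ are convex and bounded in $L^\infty$. They are closed in $L^2$: pass to a subsequence along which the functions converge almost everywhere and the matrices $\Sigma$ converge. Hence they are weak* compact.

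Assume $c=\underline{\mathsf R}<\infty$ and apply Lemma 7. The laws $Q_h$ do not charge $\infty$. Fix $R$, and let $U_n'$ be the projection of $U_n$ onto a Euclidean ball containing $B[-R,R]^p$. For $h$ in this cube,
$$\limsup_nE_{n,h}|U'_n-Bh|^2\le c.$$
Let $M_n(h)=E_{n,h}U_n'$. Let $\psi_{n,h}$ be $\sigma_n\sum_iE_{n,h}[U_n'\mid X_i=\cdot\,]$, centred under $P$. Differentiating the product measure gives
$$\nabla M_n(h)=P[\psi_{n,h}s_n^\top].$$
Since $dP_{n,h}/dP\to1$ uniformly, Lemma 9 gives, uniformly on the cube,
$$\mathcal E(\psi_{n,h})\le(1+o(1))E_{n,h}|U_n'-Bh|^2.$$

Let $\bar\psi_n$ be the average of $\psi_{n,h}$ over the cube. By convexity and bounded convergence, $\limsup_n\mathcal E(\bar\psi_n)\le c$. On the faces of the cube, $\limsup_n|M_n(h)-Bh|\le\sqrt c$. Integrating each partial derivative therefore gives
$$P[\bar\psi_ns_n^\top]=B+O(\sqrt c/R)+o(1).$$
Take weak* limit points as $n\to\infty$ and then as $R\to\infty$. We obtain a centred $\psi$ with $\mathcal E(\psi)\le c$ and $P[\psi s^\top]=B$. This holds for every $s$, so the finite intersection property yields an influence function with $\mathcal E(\psi)\le c$. ∎

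## 6. Proofs of Theorem 3 and Proposition 4

### Reduction to additive noise

Call a real random variable $\xi$ a *unit noise* if $d(\xi,\xi+t)\le|t|$ for all $t$.

*Part (a).* Take $s=g$ with $\kappa_g=2|\dot\chi(g)|/P|g|>0$. Since $\lambda=0$, the error of a 1-rule is $Z\sim K_0$, and
$$d(Z,Z+Bh)\le\|Dh\|\le|h|\,P|g|/2.$$
Thus $Z/\kappa_g$ is a unit noise.

Conversely, if $\kappa<\infty$, the Hahn–Banach theorem represents $\dot\chi$ by a function bounded by $\kappa/2$. After centring, this is an influence function with $\mathcal K_\psi\subset[-\kappa,\kappa]$. Together with (4), this gives
$$\mathsf C=\kappa^\gamma\inf\{E|\xi|^\gamma:\ \xi\text{ a unit noise}\}.\tag{6}$$

*Part (b).* The upper bound is (4). For the lower bound fix $v>1$. Choose a partition $\Pi_1$ on whose cells $\psi$ varies so little that $\psi_1=E[\psi\mid\Pi_1]$ satisfies
$$\mathcal K_\psi\subset v\mathcal K_{\psi_1},\qquad \operatorname{Cov}\psi\preceq v^2\operatorname{Cov}\psi_1.$$
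Use the scores $\sum_j(h_j/q_j)1_{C_j}$, for $h\in E_{\Pi_1}$. Consider a 1-rule on a refinement $\Pi$ of $\Pi_1$, and let $A$ be summation to $\Pi_1$. Then $AD=I$, $\|Dh\|=\|h\|$, and $B$ maps the unit ball of $E_{\Pi_1}$ onto $\mathcal K_{\psi_1}$.

The Gaussian vectors $A\mathbb G$ and $\mathbb G^\perp=\mathbb G-DA\mathbb G$ are uncorrelated, hence independent. So the error is the independent sum $Z=BA\mathbb G+\xi_1$, where $\xi_1$ is drawn from $K_{\mathbb G^\perp}$. Here $BA\mathbb G$ is distributed as $\sqrt\lambda Z_{\psi_1}$, and $\xi_1$ is admissible for $\psi_1$ by Lemma 6(1).

It follows that $vZ$ is distributed as $\sqrt\lambda Z_\psi+\xi$, where $\xi$ is $v\xi_1$ plus an independent Gaussian. This $\xi$ is admissible for $\psi$. Letting $v\downarrow1$ proves the variational formula.

### Optimal noise for (ε,δ)-DP and GDP

We use an anti-concentration argument, as in [AR]. For a unit noise $\xi$, put $u=\Pr(\xi\le-t)$. Then
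$$\Pr(-t<\xi\le t)\le\Lambda_{2t}(u)-u\le2F(t)-1,$$
because $F$ is symmetric and unimodal. So $|\xi|$ stochastically dominates $|\xi_F|$. The function $x\mapsto E|\sqrt\lambda Z_\psi+x|^\gamma$ is even and nondecreasing in $|x|$. This proves the scalar claims of (a) and (b) in these two regimes.

Now let $a=1$. Adding a small independent Gaussian preserves admissibility. So, for lower bounds on $E|\xi|^2$, Lemma 6(4) lets us assume that $\xi$ has a density $f$ with
$$f(z+u)\ge e^{-\|u\|_{\mathcal K_\psi}}f(z).\tag{7}$$
If $\mathcal K_\psi$ is a ball of radius $\kappa$, the density of $|\xi|/\kappa$ is therefore $t^{m-1}e^{-t}$ times a nondecreasing function. Hence $E|\xi|^2\ge m(m+1)\kappa^2$. The $K$-norm density $f\propto e^{-|z|/\kappa}$ of [HT] attains equality. This completes (b).

### Absolute error under zCDP

Airy noise was proposed in [AACGKS] for the large-composition regime. We show that, suitably scaled, it satisfies zCDP at all Rényi orders and is optimal in (6).

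Let $X$ have density $f\propto\operatorname{Ai}(|x|-e_0)^2$, and put $u=-f'/(2f)$. The function $u$ is odd and $C^1$, and Airy's equation gives
$$u'=u^2+e_0-|x|.\tag{8}$$
The Hadamard product for $\operatorname{Ai}$ gives $u'(x)=\sum_k(x-e_0-a_k)^{-2}$ for $x\ge0$, where $a_k<-e_0$ are its zeros. Thus $0<u'\le e_0$, $u''<0$ and $u'''>0$ on $(0,\infty)$.

*Lower bound.* Let $\xi$ be a unit noise with $E|\xi|<\infty$. Its translate by $t$ has $\chi^2$-divergence at most $e^{t^2}-1$ from it. Apply Cauchy–Schwarz and let $t\to0$. For $c>0$ this gives
$$Eu'(c\xi)\le c^{-1}\big(Eu(c\xi)^2\big)^{1/2}\le Eu(c\xi)^2+\frac1{4c^2}.$$
By (8), $E|\xi|\ge e_0/c-1/(4c^3)$. At $c^2=3/(4e_0)$ the right side equals $4(e_0/3)^{3/2}$.

*The candidate.* Integration by parts gives $Eg'(X)=2E[u(X)g(X)]$. The choices $g=u$ and $g=xu'$ yield $Eu'(X)=2Eu(X)^2=E|X|$. By (8), the common value is $2e_0/3$. So $\xi_*=\sqrt{4e_0/3}\,X$ has $E|\xi_*|=4(e_0/3)^{3/2}$, and its location score $S_*$ has variance one. It remains to show that $\xi_*$ is a unit noise.

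*Step 1: $Ee^{tS_*}\le e^{t^2/2}$ for all $t$.* Let $\varphi$ be the density of $u(X)$, so that $\varphi(u(x))=f(x)/u'(x)$. On $(0,\infty)$ put $w=uu'=(1+u'')/2$. This function is increasing and lies in $(0,1/2)$. Direct differentiation gives
$$H(x):=-\frac{(\log\varphi)'(u(x))}{u(x)}=\frac{4-1/w}{u'},\qquad u'^2w^2H'=u'^3-2w(1-2w)^2.$$
From (8) and $e_0>1.018$ we get $u(\frac12)>0.384$. Hence $u'(\frac12)>0.665$ and $w(\frac12)>\frac14$.

On $(0,\frac12]$ we have $u'^3>4/27\ge2w(1-2w)^2$, so $H'>0$. On $[\frac12,\infty)$, the function $H$ is a product of positive increasing functions. Thus $H$ is increasing, which means that $y\mapsto\log\varphi(\sqrt y)$ is strictly concave.

Let $\varphi_0$ be the centred normal density with the same variance as $\varphi$. By concavity, $\{z:\varphi(z)>\varphi_0(z)\}$ is an interval in the variable $z^2$. It is bounded, since the masses and variances agree. Let $l$ be the chord of the convex function $y\mapsto\cosh(t\sqrt y)$ over this interval. Then
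$$\int\cosh(tz)(\varphi-\varphi_0)\,dz=\int\big(\cosh(tz)-l(z^2)\big)(\varphi-\varphi_0)\,dz\le0.$$
Since $S_*$ is a multiple of $u(X)$, Step 1 follows.

*Step 2: Rényi bounds.* We use the interpolation familiar from Wang's Harnack inequality [W]. Fix $t>0$, $p_0>1$, and a measurable $g$ bounded between two positive constants. For $0\le y\le t$ put
$$p(y)=p_0-(p_0-1)y/t,\qquad \Psi(y)=\frac{\log E\,g(\xi_*+y)^{p(y)}}{p(y)}.$$
Let $V$ be $g(\xi_*+y)^{p(y)}$ normalized to have mean one, and let $\mathcal H=E[V\log V]$. Step 1 and the entropy inequality give $|E[VS_*]|\le\sqrt{2\mathcal H}$. Therefore
$$\Psi'\le-\frac{|p'|\,\mathcal H}{p^2}+\frac{\sqrt{2\mathcal H}}p\le\frac1{2|p'|}.$$
Integrating over $[0,t]$ gives
$$Eg(\xi_*+t)\le\big(Eg(\xi_*)^{p_0}\big)^{1/p_0}e^{t^2/(2(p_0-1))}.$$
By duality, with $\alpha=p_0/(p_0-1)$, this says $D_\alpha(\xi_*+t\,\|\,\xi_*)\le\alpha t^2/2$. Symmetry gives the reverse direction. So $\xi_*$ is a unit noise, and Theorem 3 is proved. ∎

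### Proof of Proposition 4

Take $\theta_0=0$. By Lemma 6(4), the exponential mechanism [MT]
$$K_y(dz)\propto e^{-\|y-Dz\|/2}\,dz$$
is a 1-rule whenever $D$ is injective. As the partition is refined, $\|Dz\|\to|z|/\sqrt{2\pi}$ uniformly on the unit sphere. So its mean squared error tends to $8\pi p(p+1)$.

For the lower bound we use a volume argument, as in [HT]. The reverse Urysohn inequality of Figiel, Tomczak-Jaegermann and Pisier [AGM, Chapter 6] states the following. For every symmetric convex body $\mathcal K\subset\mathbb R^p$ there is a positive definite $M$ with $\det M=1$ and
$$E\sup_{u\in\mathcal K}\langle Mu,X\rangle\le Cp\log(p+1)\operatorname{vol}(\mathcal K)^{1/p},\qquad X\sim N(0,I_p).$$
An influence function has $E[\psi(X)X^\top]=I$, and $\psi(X)\in\mathcal K_\psi$ almost surely. For $\mathcal K=\mathcal K_\psi$ the left side is therefore at least $\operatorname{tr}M\ge p$. Hence $\operatorname{vol}(\mathcal K_\psi)^{1/p}\ge1/(C\log(p+1))$.

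Integrating (7) over $u$ gives $\|f\|_\infty\le1/(p!\operatorname{vol}\mathcal K_\psi)$. The Gaussian maximum entropy bound gives $E|\xi|^2\ge\frac p{2\pi e}\|f\|_\infty^{-2/p}$. Combining these bounds proves the claim. ∎

## 7. Proof of Theorem 5

Put $\sigma^2=1/(2n^2\rho_n)$, and let $\Psi_n(N)$ be the expression minimized in the theorem. For $N>1$, all sums run over $0<|j|<N$. Define
$$\omega_j=1-|j/N|^\nu,\qquad b_j(\mu)^2=\int(2-2\cos2\pi jt)\,\mu(dt),\qquad \Gamma_N=\max_\mu\sum_j\omega_jb_j(\mu),$$
where $\mu$ ranges over probability measures on the circle. Fix a maximizer $\mu$, and write $b_j=b_j(\mu)$.

### Three facts about the maximizer

First, every $b_j$ is positive. Otherwise, mixing in the uniform law would increase the objective at an infinite rate. Differentiating towards a point mass then gives
$$\sum_j\frac{\omega_j}{b_j}(2-2\cos2\pi jt)\le\Gamma_N\qquad\text{for all }t.\tag{9}$$

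Second, $\Gamma_N/N\to G_\nu$. Rescaling a fixed measure on $\mathbb R$ and using Riemann sums gives $\liminf\Gamma_N/N\ge G_\nu$. For the converse, lift $\mu$ to a law $\tilde\mu$ on $\mathbb R$ by sending $t$ to $t+k$, $k\in\mathbb Z$, with probability $\sin^2(\pi t)/(\pi(t+k))^2$. By Poisson summation, $u\mapsto\int\cos(2\pi ut)\,\tilde\mu(dt)$ is the piecewise linear interpolation of $j\mapsto\int\cos(2\pi jt)\,\mu(dt)$. Concavity of the square root and bounded variation of $(1-|u|^\nu)_+$ then give $NG_\nu\ge\Gamma_N-O(1)$.

Third, for every $c>0$,
$$\Gamma_N+(1-c)\sum_j(1-\omega_j)b_j=\sum_j(1-c|j/N|^\nu)b_j\le\Gamma_{c^{-1/\nu}N}.$$
Divide by $N$, let $N\to\infty$, and let $c\to1$ from both sides. This gives
$$\frac1N\sum_j(1-\omega_j)b_j\to\frac{G_\nu}\nu.\tag{10}$$

From now on $N$ minimizes $\Psi_n$. Then $N\to\infty$ and
$$2\nu SN^{-2\nu}=A_\nu N/n+2G_\nu^2\sigma^2N^2.\tag{11}$$

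### Upper bound

With independent standard normals $\xi_j$, estimate the coefficients by
$$\hat\theta_j=\frac{\omega_j}n\sum_i\phi_j(X_i)+\sigma\sqrt{\omega_jb_j\Gamma_N}\;\xi_j,$$
and estimate the remaining coefficients by zero. By (9), changing one record shifts the mean by at most $\sqrt{2\rho_n}$ in the Mahalanobis norm of the noise. So the estimator is $\sqrt{2\rho_n}$-GDP.

Its squared bias is at most $SN^{-2\nu}$. Since $\phi_j^2+\phi_{-j}^2=2$, its variance is at most $\sum_j\omega_j^2/n+\sigma^2\Gamma_N^2$. As $\sum_j\omega_j^2\sim A_\nu N$, its risk is at most $(1+o(1))\Psi_n(N)$.

### Lower bound

Assume first that $\rho_n\to0$.

*The prior.* Put
$$t_j=\frac{\omega_j/n+\sigma^2\Gamma_Nb_j}{1-\omega_j}.$$
We have $\sum_j\omega_j(1-\omega_j)\sim A_\nu N/(2\nu)$. With (10) and (11), this gives
$$\sum_j|j|^{2\nu}t_j=N^{2\nu}\sum_j(1-\omega_j)^2t_j\to S,\qquad t_j\le CN^{-\nu-1}|j|^{-\nu}.\tag{12}$$

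Fix $\eta>0$. Let $\theta_j=\sqrt{t_j}\,\zeta_j$, where the $\zeta_j$ are i.i.d. with a smooth compactly supported density, $E\zeta_j^2<1$, and Fisher information at most $1+\eta$. A smoothly truncated normal law has these properties.

By (12), $\sum_j\sqrt{t_j}\le CN^{1/4-\nu/2}\to0$. So $f_\theta=1+\sum_j\theta_j\phi_j$ tends to one uniformly on the support of the prior. Also $|j|^{2\nu}\theta_j^2\le C/N$. Hoeffding's inequality therefore shows that $f_\theta\in\mathcal F$ except with prior probability $e^{-cN}$.

Given a zCDP estimator, let $T_j$ be its Fourier coefficients, truncated to the range of the prior. The loss $|T-\theta|^2$ is uniformly bounded. So the maximal risk over $\mathcal F$ is at least the Bayes risk of $T$ minus $O(e^{-cN})$. This error term is $o(\Psi_n(N))$.

*Bias.* Let $M(\theta)=E_\theta T$, and let $\psi_\theta$ be the function in Lemma 9. Differentiating the product density gives
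$$x_j(\theta):=\frac{\partial M_j}{\partial\theta_j}=\int_0^1\psi_{\theta,j}\,\phi_j.$$
Let $\bar x_j$ be the prior mean of $x_j(\theta)$. Integration by parts and Cauchy–Schwarz, as in the van Trees inequality, give
$$E(M_j(\theta)-\theta_j)^2\ge\frac{t_j(1-\bar x_j)^2}{1+\eta}.$$

*Variance.* Since $f_\theta\to1$ uniformly, Bessel's inequality gives
$$E_\theta|\psi_\theta|^2\ge(1-o(1))\sum_jx_j(\theta)^2.$$
To bound $\Gamma(\psi_\theta)$, take $U$ uniform on the circle and $V\sim\mu$ independent. Put
$$\Delta=\psi_\theta(U)-\psi_\theta(U+V),\qquad Y_j=\frac{\phi_j(U)-\phi_j(U+V)}{b_j}.$$
For any $g\in L^2$, translation invariance gives $E[(g(U)-g(U+V))Y_j]=b_j\int g\phi_j$. Hence $EYY^\top=I$ and $E\langle\Delta,Y\rangle=\sum_jb_jx_j(\theta)$.

If $\Sigma$ attains $\Gamma(\psi_\theta)^2$, then $\langle\Delta,Y\rangle^2\le Y^\top\Sigma Y$ almost surely. Taking expectations gives
$$\Gamma(\psi_\theta)^2\ge\Big(\sum_jb_jx_j(\theta)\Big)^2.$$

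*Conclusion.* By Lemma 9 and Jensen's inequality, the Bayes risk is at least
$$\frac{1-o(1)}{1+\eta}\Big\{\sum_jt_j(1-\bar x_j)^2+\frac1n\sum_j\bar x_j^2+\sigma^2\Big(\sum_jb_j\bar x_j\Big)^2\Big\}.$$
By the choice of $t_j$, this convex quadratic is stationary at $\bar x=\omega$. By (12), the value of the braces there is $(1+o(1))\Psi_n(N)$. Now let $\eta\downarrow0$.

By passing to subsequences, it remains to treat $\rho_n$ bounded away from zero. In that case, setting $\sigma=0$ changes $\min\Psi_n$ by a factor $1+o(1)$, because the non-private minimizer satisfies $N=o(n)$. The argument above then applies with $\sigma=0$. It uses only the first term of Lemma 9, which does not require privacy.

### The value of $G_\nu$

Put $\omega(u)=(1-|u|^\nu)_+$. Taking $\mu$ uniform on $[-R,R]$ and letting $R\to\infty$ gives
$$G_\nu\ge\sqrt2\int\omega=\frac{2\sqrt2\,\nu}{\nu+1}.$$
If $\nu\le1$, Pólya's criterion gives $\int\omega(u)\cos(2\pi ut)\,du\ge0$ for all $t$. The inequality $\sqrt{1-x}\le1-x/2$ then gives equality.

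If $\nu>1$, then
$$\int\omega(u)\cos2\pi u\,du=\frac\nu\pi\int_0^1u^{\nu-1}\sin2\pi u\,du<0.$$
Moving mass $\eta$ from the uniform law to the point $1$ gives $G_\nu\ge\sqrt2\int\omega(u)\sqrt{1-\eta\cos2\pi u}\,du$. For small $\eta>0$ this exceeds $\sqrt2\int\omega$. ∎
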